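\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{a4wide,enumerate,amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\HX}{\widehat{X}}
\newcommand{\coh}{\operatorname{Coh}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\DT}{\operatorname{DT}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\om}{\omega}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
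\newcommand{\T}{\mathscr{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[The Optimal Bogomolov-Gieseker Type Inequality]
{Attractor Flows and the Optimal Bogomolov-Gieseker Type Inequality on Abelian Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Chern characters of the semistable objects for the Bridgeland stability condition attached to any complexified ample class on any abelian threefold, twisted or not. In particular, the strong Bogomolov-Gieseker type inequality is replaced by an exact bound on the third Chern character, which is attained. The proof follows the attractor flow, and shows that every integral class whose central charge has no zero is the class of a semistable object.
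\end{abstract}

\maketitle

\section*{Introduction}

Bayer, Macr\`i and Toda proposed in \cite{BMT} to construct Bridgeland stability conditions (see \cite{Bri1}) on a threefold by tilting coherent sheaves twice. Their construction rests on a Bogomolov-Gieseker (B-G for short) type inequality for tilt stable objects with zero tilt slope, whose strong form is $\ch_3^B\le \om^2\ch_1^B/18$. Maciocia and Piyaratne proved it for a principally polarized abelian threefold with Picard rank one (see \cite{MP1,MP2}). It was then extended to all abelian threefolds in \cite{BMS}, and by another method in \cite{Piy}. The full support property was proved in \cite{OPT}, so that every complexified ample class $z=B+i\om$ has a stability condition $\sigma_z$. More recently, stability conditions were constructed on all smooth projective varieties in \cite{Li}; see \cite{LLPZ} for B-G type inequalities on general threefolds. Inequalities of this kind are only necessary conditions for the existence of a semistable object. The aim of this paper is to give a condition which is also sufficient. We do so for every abelian threefold, every $z$ and every integral class, without passing to multiples (see Theorem \ref{thm:trees}). It yields the largest value of $\ch_3$ on tilt semistable objects with zero tilt slope and given $\ch_0,\ch_1,\ch_2$, that is, the optimal form of the strong B-G type inequality (see Theorem \ref{thm:optimal}).

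Let us call a class attractive if its central charge does not vanish anywhere on the complexified ample cone. For a class $e^{c_1/r}(r,0,-\beta,-n)$ of positive rank, this says that $\beta$ is semipositive and $rn^2\le 4\Pf(\beta)$. We show that every attractive integral class is the Chern character of a $\sigma_z$-semistable object for every $z$ (see Theorem \ref{thm:exist}). This is a threefold analogue of Yoshioka's existence theorem for abelian surfaces in \cite{Yos}, and we borrow his idea of combining deformations with relative Fourier-Mukai transforms (FMTs for short). They reduce the problem to rank one. There we use the curve counts of \cite{BOPY,OS1,OS2}, together with the invariance under wall-crossing proved in \cite{OPT}.

For any other class $v$ we move $z$ in the direction in which the normalized mass of $v$ decreases fastest. A semistable object has to break up before its central charge vanishes, and the same can then be done with its factors. We prove that this process stops, giving a finite tree with attractive classes at the leaves. We also prove that every such tree comes from a semistable object. The point here is that translations and twists by degree zero line bundles supply enough extensions to cross each wall backwards. The results remain true in the presence of a Brauer class (see Theorem \ref{thm:twisted}). As a by-product we get the integral Hodge conjecture for all twisted abelian threefolds.

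The attractor flow is due to Ferrara, Kallosh and Strominger (see \cite{FKS}), and the idea that trees of flow lines decide the existence of semistable objects is Denef's (see \cite{Den,DM}). It was developed for Donaldson-Thomas invariants in \cite{KS}, and for the local projective plane in \cite{BDLP}. Douglas, Reinbacher and Yau used attractors in \cite{DRY} to predict the existence of stable sheaves on Calabi-Yau threefolds. The closest work to Theorem \ref{thm:exist} is that of Hotchkiss and Perry. In \cite{HP} they produced stable objects in specially chosen classes on twisted abelian threefolds by specializing to the same curve counts. Our arguments take the existence of $\sigma_z$ as an input, so they do not give a new proof of the strong B-G type inequality. Also, the criterion concerns semistable rather than stable objects, and outside the attractive range it is a finite recursion rather than a closed formula.

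\section*{Notation}

\begin{enumerate}[(i)]
\item $X$ is an abelian threefold over $\C$, with dual $\HX$, and $\Gamma=H_1(X,\Z)$. The group $G=X\times\HX$ acts on objects of $D^b(X)$ by $(x,P)E=t_x^*E\otimes P$.

\item $N$ is the lattice of Hodge classes $v=(v_0,v_1,v_2,v_3)$ in $H^{2*}(X,\Z)$. It contains all Chern characters. The Euler form $\chi$ on $N$ is alternating, integral and non-degenerate. By the hard Lefschetz theorem $N$ has rank $2\rho(X)+2$, and $N_\Q$ is spanned by the Chern characters of line bundles.

\item Poincar\'e duality identifies $H^{6-k}(X,\Z)$ with $\bigwedge^k\Gamma$, and the Pontryagin product $*$ with the wedge product. For $\beta\in H^4(X,\R)$ we define $\Pf(\beta)$ by $\beta*\beta*\beta=6\Pf(\beta)[X]$. A $(2,2)$-class is semipositive if its degree on every K\"ahler class is non-negative. It has type $(d_1,d_2,d_3)$ if it equals $\sum d_i\,e_{2i-1}\wedge e_{2i}$ in some oriented basis of $\Gamma$. We do not ask that the $d_i$ divide one another.

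\item $\HH=\HH(X)$ is the set of $z=B+i\om\in\NS_\C(X)$ with $\om$ ample. We put
\[
V=\frac{\om^3}{6},\qquad Z_z(v)=-\int_Xe^{-z}v=\chi(v,e^z),\qquad M_z(v)=\frac{|Z_z(v)|}{\sqrt V}.
\]

\item $\|v\|_z$ is the $L^2$ norm of the translation invariant form representing $e^{-B}v$, for the flat K\"ahler metric in the class $\om$. So $|\chi(u,v)|\le\|u\|_z\|v\|_z$.

\item A tangent vector $\dot z$ to $\HH$ at $z$ is a complex $3\times3$ matrix in a unitary frame for $\om$, and we put $|\dot z|^2=\tr(\dot z\dot z^*)$. The group generated by $\End(X)_\R^\times$ and the translations by $\NS_\R(X)$ acts transitively on $\HH$ by isometries. Hence this metric is complete.
\end{enumerate}

\section{Preliminaries}
\label{sec:prelim}

\subsection{Stability conditions on abelian threefolds}
Suppose that $B$ is rational and that $\om$ is a real multiple of a rational ample class. As in \cite{BMT}, let $\B_{\om,B}$ be the tilt of $\coh(X)$ at twisted slope zero. The tilt slope on it is $\nu_{\om,B}=\Im Z_z/\om^2\ch_1^B$, with value $+\infty$ when the denominator vanishes. Let $\A_{\om,B}$ be the tilt of $\B_{\om,B}$ at tilt slope zero. The strong B-G type inequality says that
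\begin{equation}\label{eq:BG}
\ch_3^B(E)\le\frac{\om^2}{18}\ch_1^B(E)
\end{equation}
when $E$ is tilt semistable with $\nu_{\om,B}(E)=0$.

\begin{thm}[\cite{MP2,BMS,OPT}]\label{thm:known}
The inequality \eqref{eq:BG} holds on $X$. There is a continuous family of stability conditions $\sigma_z=(Z_z,\PP_z)$, $z\in\HH$, with the support property on $N_\R$, whose heart is $\A_{\om,B}$ for $B,\om$ as above. Skyscraper sheaves are $\sigma_z$-stable, and $G$ preserves each category $\PP_z(\phi)$.
\end{thm}

We say that $v\in N$ is \emph{effective at $z$} if it is the Chern character of a non-zero $\sigma_z$-semistable object, and \emph{everywhere effective} if this holds for all $z\in\HH$. A \emph{part} of $v$ at $z$ is a class $u$ such that $u$ and $v-u$ are the classes of non-zero objects of the same category $\PP_z(\phi)$. By the support property there are finitely many parts. It also gives the usual local description of walls (see \cite[Section 9]{Bri2} and \cite[Proposition 3.3]{BaM}).

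\begin{lem}\label{lem:local}
Fix $0\ne v\in N$ and $z_0\in\HH$. For all $z$ in a neighbourhood of $z_0$, an object $E$ of class $v$ is $\sigma_z$-semistable if and only if it lies in some $\PP_{z_0}(\phi)$ and $\Im\big(Z_z(F)/Z_z(v)\big)\le0$ for all its subobjects $F$ in that category. In particular the set on which $v$ is effective is closed.
\end{lem}

\subsection{Isogenies, FMTs and families}

\begin{prop}\label{prop:functors}
We have the following:
\begin{enumerate}[(i)]
\item for a line bundle $L$, an object $E$ is $\sigma_z$-semistable if and only if $E\otimes L$ is $\sigma_{z+c_1(L)}$-semistable;
\item for an isogeny $f$, the functor $f^*$ takes $\sigma_z$-semistable objects to $\sigma_{f^*z}$-semistable ones, and $f_*$ does the reverse; and
\item for an equivalence $\Phi:D^b(X)\to D^b(Y)$ of abelian threefolds there is a biholomorphism $z\mapsto z'$ from $\HH(X)$ to $\HH(Y)$ such that $\Phi\cdot\sigma_z=\sigma_{z'}$ up to the action of $\C$.
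\end{enumerate}
\end{prop}

\begin{proof}
These facts are known, and we only indicate where they come from. By continuity it is enough to check (i) and (ii) for rational $z$, and then (i) is clear from the construction. By \cite[Proposition 6.1]{BMS}, $f^*$ respects the double tilted hearts. So, up to the factor $\deg f$, $\sigma_z$ is the stability condition induced from $\sigma_{f^*z}$ as in \cite{MMS}. This gives (ii), since $f^*f_*F$ is a sum of translates of $F$.

In (iii) the statement about central charges is in \cite{GLO}. If the kernel is a shifted vector bundle, the equality holds for some $z$ by \cite[Theorem 1.1]{Piy}. It then holds for all $z$, because a stability condition is locally determined by its central charge. Every equivalence is a composite of such FMTs.
\end{proof}

Recall that an equivalence as in (iii) identifies the lattices $N$. We shall often use the following one. Let $C\subset X$ be an elliptic curve and $k\in\Z$. The FMT with the Poincar\'e kernel turns $*$ into the cup product, and $[C]$ into a divisor class of square zero. Conjugating the twist by a line bundle on $\HX$, we get an autoequivalence of $D^b(X)$ which acts by
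\begin{equation}\label{eq:move}
v\longmapsto v+k\,[C]*v .
\end{equation}

By \cite[Theorems 1.3 and 1.4]{BLMNPS}, the double tilt construction gives a stability condition over the base of a family of abelian threefolds, and the relative moduli spaces are proper. We need the following consequence.

\begin{prop}\label{prop:families}
Let $\mathcal X\to T$ be a projective family of abelian threefolds over a smooth variety. Let $B$ and $\om$ be $\Q$-divisors on $\mathcal X$ with $\om$ relatively ample, and let $v$ be a flat family of integral Hodge classes. Then the set of $t\in T$ such that $v$ is effective at $B+i\om$ on $\mathcal X_t$ is Zariski closed.
\end{prop}

\subsection{Curve counting invariants}
Let $v=(1,0,-\beta,-n)\in N$, where $\beta$ is semipositive of type $(d_1,d_2,d_3)$ with $d_i>0$, and $0<n^2\le4d_1d_2d_3$. Let $\DT(v)$ be the reduced Donaldson-Thomas invariant, which counts $G$-orbits of torsion free sheaves of class $v$.

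\begin{thm}\label{thm:DT}
For classes $v$ of this form we have the following:
\begin{enumerate}[(i)]
\item {\rm(\cite{Gul,BOPY})} $\DT(v)$ depends only on $n$ and the type of $\beta$, and not on $X$;
\item {\rm(\cite[Theorem 1.1, Proposition 1.2 and Section 1.6]{OPT})} $\DT(v)$ is invariant under autoequivalences, and it equals the invariant counting $\sigma_z$-semistable objects for any $z$, so that $v$ is everywhere effective if $\DT(v)\neq0$; and
\item {\rm(\cite{BOPY,OS1,OS2}, see \cite[Section 20]{HP})} $\DT(v)\ne0$ if $\beta$ has type $(1,1,d)$.
\end{enumerate}
\end{thm}

In fact, in case (iii), $|\DT(v)|$ is the coefficient of $y^nq^d$ in
\[
\Big(\sum_{k\in\Z}y^{k+1/2}q^{k(k+1)/2}\Big)^2\prod_{m\ge1}(1-q^m)^{-6},
\]
which is positive for $d\ge\lfloor n^2/4\rfloor$.

\section{The Discriminant and the Attractor Flow}
\label{sec:flow}

\subsection{Real coordinates on the space of central charges}
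Let $\Delta$ be the quartic discriminant on $H^{2*}(X,\R)$ (see \cite[Appendix A]{OPT}). It is the polynomial which is invariant under multiplication by $e^b$ for $b\in H^2(X,\R)$ and satisfies
\[
\Delta(r,0,-\beta,-n)=4r\Pf(\beta)-r^2n^2 .
\]
A unitary frame for $\om$ gives an orthonormal basis of $H^{2*}(X,\R)$ for $\|\cdot\|_z$. The coefficients of $\Delta$ in this basis do not depend on $z$.

The next proposition is a standard piece of special geometry (compare \cite{Hit}). We include the proof because the formulas are used afterwards.

\begin{prop}\label{prop:U}
The map $(c,z)\mapsto h=\Im(ce^z)$ is a diffeomorphism from $\C^*\times\HH$ onto a connected component $\U$ of $\{\Delta>0\}\subset N_\R$. Writing $Z_h=cZ_z$, we have
\begin{equation}\label{eq:Zh}
Z_h(u)=\partial_u\sqrt{\Delta}\,(h)+i\,\chi(u,h)\qquad\text{for }u\in N_\R .
\end{equation}
\end{prop}

\begin{proof}
Put $\Omega=ce^z$ and $S=|c|^2V$. If $r=\Im c$ is non-zero, then
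\begin{equation}\label{eq:normal}
e^{-h_1/r}h=\Big(r,\ 0,\ -\frac{|c|^2\om^2}{2r},\ \frac{2\,\Re(c)\,|c|^2V}{r^2}\Big).
\end{equation}
As $\Pf(\om^2/2)=V^2$, we get $\Delta(h)=4S^2$. By continuity this holds for all $c$.

A tangent vector to $\C^*\times\HH$ gives a variation
\[
\dot\Omega=a\Omega+\xi,\qquad a\in\C,\quad \xi=\Big(\dot z-\frac{\tr\dot z}{2i}\Big)\Omega .
\]
Consider the Hermitian form $\langle u,u'\rangle=-i\chi(u,\overline{u'})$. Differentiating $\langle e^z,e^{z'}\rangle=i(z-\overline{z'})^3/6$ gives
\[
\langle\Omega,\Omega\rangle=8S,\qquad\langle\xi,\Omega\rangle=0,\qquad\langle\xi,\xi\rangle=-2S|\dot z|^2 .
\]
Since $\chi(e^z,e^{z'})=(z'-z)^3/6$, the form $\chi$ vanishes on the space of variations. So if $u=\Im\dot\Omega$ and $\dot\Omega'$ is any variation, then
\begin{equation}\label{eq:pair}
\chi(u,\dot\Omega')=\tfrac12\langle\dot\Omega',\dot\Omega\rangle .
\end{equation}
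Hence $u=0$ forces $a=0$ and $\dot z=0$. The dimensions agree, so the map is a local diffeomorphism. Taking $\dot\Omega'=\Omega$ gives $Z_h(u)=4\bar aS$, while $\dot S=2\Re(a)S$. This proves the real part of \eqref{eq:Zh}, and the imaginary part is immediate. Formula \eqref{eq:Zh} recovers $\Omega$ from $h$, so the map is injective.

It remains to see that the image is closed in $\{\Delta>0\}$. Suppose that $\Im(c_ke^{z_k})$ converges to a point with $\Delta>0$. By \eqref{eq:Zh} the classes $c_ke^{z_k}$ converge. We have $|z^3/6|\ge V$ on $\HH$, so their top components have absolute value at least $S_k/|c_k|$. Therefore $c_k$ has a non-zero limit, and $z_k$ converges. The limit of $\om_k$ is nef and has positive volume, so it is ample.
\end{proof}

\subsection{The flow}
We say that $v\in N_\R$ is \emph{aligned} with $h\in\U$ if $Z_h(v)\in\R_{>0}$. The \emph{flow line} of such a pair is the ray $h+tv$, $0\le t<t_\infty$, continued for as long as it stays in $\U$ and is aligned with $v$. We write $z_t$ for its image in $\HH$ and put $M=M_{z_t}(v)$. A flow line starts over any $z$ with $Z_z(v)\ne0$, as one sees by taking $c=Z_z(v)^{-1}$.

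\begin{prop}\label{prop:flow}
There is a constant $\delta>0$ such that the following hold along every flow line:
\begin{enumerate}[(i)]
\item if $t_\infty<\infty$, then $h'=h+t_\infty v$ lies in $\U$ and $Z_{h'}(v)=0$;
\item $M=4\frac{d}{dt}\sqrt S$, and $M$ is non-increasing; and
\item if $v\notin\U$, then $\frac{d}{dt}\log M\le-\delta|\dot z|$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\chi(v,h+tv)=0$ for all $t$, and $\Delta$ increases along the flow line by \eqref{eq:Zh}. So (i) follows from Proposition \ref{prop:U}.

In the notation of the previous proof, $v=\Im(a\Omega+\xi)$ and $\chi(v,\Omega)=4\bar aS$. Thus $a>0$, $\dot S=2aS$ and $M=4a\sqrt S=4\frac d{dt}\sqrt S$. By \eqref{eq:pair} the derivative of $\chi(v,\Omega)$ is $4a^2S-S|\dot z|^2$. As $M=\chi(v,\Omega)/\sqrt S$, we find
\[
\dot M=-\sqrt S\,|\dot z|^2,\qquad \frac{d}{dt}\log M=-\frac{|\dot z|^2}{4a}.
\]
This proves (ii). Next, $v/a=\Im\Omega+\Im\xi/a$. Here $\Delta(\Im\Omega)=4S^2$, while $\|\Im\Omega\|_z$ and $\|\xi\|_z$ are bounded by absolute constants times $\sqrt S$ and $|\dot z|\sqrt S$ respectively. So there is an absolute constant $\delta>0$ such that, if $|\dot z|/4a\le\delta$, then $\Delta>0$ on the segment from $\Im\Omega$ to $v/a$. In that case $v\in\U$, which proves (iii).
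\end{proof}

\begin{defn}
A non-zero class $v\in N_\R$ is attractive if it lies in the closure of $\U$.
\end{defn}

\begin{prop}\label{prop:attr}
A non-zero class $v$ is attractive if and only if $Z_z(v)\ne0$ for all $z\in\HH$. If $v=e^{b}(r,0,-\beta,-n)$ with $r>0$, this holds if and only if $\beta$ is semipositive and $\Delta(v)\ge0$.
\end{prop}

\begin{proof}
If $Z_z(v)$ never vanishes, then a flow line has $t_\infty=\infty$. So $v=\lim(h+tv)/t$ is attractive. Conversely, for $h=\Im(ce^{z_0})$ we have
\[
12i\,Z_z(h)=c(z-z_0)^3-\bar c(z-\bar z_0)^3 .
\]
After a real translation and a choice of frame, $z_0$ is the scalar matrix $i$. Then $(z+i)^*(z+i)-(z-i)^*(z-i)=4\om$ is positive definite. So $|\det(z-i)|<|\det(z+i)|$, and $Z_z(h)\neq0$. For a non-zero limit $v$ of such classes, $Z_z(v)$ is not identically zero, and so it has no zero by Hurwitz's theorem.

The conditions in the second statement are necessary by \eqref{eq:normal}. For the converse we may assume $b=0$. Fix an ample class $H$. Replacing $\beta$ by $\beta+sH^2$ with $s>0$ small, we may assume that $\Delta(v)>0$. Now deform $n$ linearly to $0$, and then $\beta$ linearly to $rH^2/2$. This joins $v$ to $\Im(ire^{iH})$ inside $\{\Delta>0\}$, so $v\in\U$.
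\end{proof}

By Propositions \ref{prop:functors} and \ref{prop:attr}, equivalences preserve attractive classes as well as everywhere effective ones.

\section{Relation of Flow Trees to the Strong B-G Type Inequality}
\label{sec:main}

\subsection{The classes of semistable objects}

\begin{defn}\label{def:tree}
Let $\T$ be the smallest subset of $N\times\U$ with the following properties:
\begin{enumerate}[(i)]
\item if $v$ is attractive and aligned with $h$, then $(v,h)\in\T$;
\item if $(u,h)\in\T$ and $(u',h)\in\T$, then $(u+u',h)\in\T$; and
\item if $(v,h+tv)\in\T$ for some $t>0$, and the segment from $h$ to $h+tv$ lies in $\U$, then $(v,h)\in\T$.
\end{enumerate}
We say that $v$ has a flow tree at $z$ if $(v,\Im(ce^z))\in\T$ for some $c\in\C^*$.
\end{defn}

So a flow tree is a finite rooted tree of segments in $\U$. Each segment is labelled by a class pointing along it, the labels add up at each vertex, and the leaves are attractive. Only the lattice $N$, the form $\chi$ and the cone $\U$ enter the definition.

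The following two theorems are proved in Sections \ref{sec:walls} and \ref{sec:exist}.

\begin{thm}\label{thm:exist}
A non-zero class $v\in N$ is everywhere effective if and only if it is attractive.
\end{thm}

\begin{thm}\label{thm:trees}
Let $v\in N$ and $z\in\HH$. There is a non-zero $\sigma_z$-semistable object with Chern character $v$ if and only if $v$ has a flow tree at $z$.
\end{thm}

\subsection{The optimal inequality}
For a non-zero triple $w=(v_0,v_1,v_2)$ of integral Hodge classes, define
\[
e_z(w)=\sup\{k\in\Z:\ ((w,k),\Im e^z)\in\T\},
\]
with $\sup\emptyset=-\infty$. Granting Theorem \ref{thm:trees}, we obtain our main result on tilt stability.

\begin{thm}\label{thm:optimal}
Let $X$ be any abelian threefold and let $z=B+i\om$, with $B$ rational and $\om$ a real multiple of a rational ample class. Every tilt semistable object $E\in\B_{\om,B}$ with $\nu_{\om,B}(E)=0$ satisfies
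\[
\ch_3(E)\le e_z\big(\ch_0(E),\ch_1(E),\ch_2(E)\big).
\]
For each $w$ with $e_z(w)\ne-\infty$ there is such an object with $\ch(E)=(w,e_z(w))$. In particular this bound is optimal, and it is never weaker than \eqref{eq:BG}.
\end{thm}

\begin{proof}
The category $\PP_z(0)[1]$ consists of the objects of $\A_{\om,B}$ with $\Im Z_z=0$. So by \cite[Lemma 3.2.1 and Remark 3.2.2]{BMT}, the objects $F$ of $\PP_z(0)$ are those which fit into a triangle
\begin{equation}\label{eq:triangle}
E\to F\to T[-1],
\end{equation}
where $E$ is zero or tilt semistable with zero tilt slope, and $T$ is a zero-dimensional sheaf. By Theorem \ref{thm:trees}, $e_z(w)$ is the supremum of $\ch_3(F)$ over those $F$ with $\ch_{\le2}(F)=w$. For such $F$ we have $\ch_{\le 2}(E)=w$ and $\ch_3(E)\ge\ch_3(F)$. So it is also the supremum of $\ch_3(E)$, which is finite by \eqref{eq:BG}.
\end{proof}

\begin{exmp}
Let $(X,L)$ be principally polarized with Picard rank one, let $\ell=c_1(L)$, and write classes in the basis $\ell^k/k!$. Let $w=(a_0,a_1,a_2)$ with $a_0>0$, and suppose that $D=a_1^2-a_0a_2$ satisfies $16D^3\ge a_0^4$. The class $(w,k)$ is attractive if and only if $k_-\le k\le k_+$, where
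\[
k_\pm=\frac{3a_0a_1a_2-2a_1^3\pm2D^{3/2}}{a_0^2}.
\]
This interval contains an integer. The tilt slope of $w$ vanishes for $B=(a_1/a_0-t)\ell$ and $\om^2=3(t^2-D/a_0^2)\ell^2$, where $t>\sqrt D/a_0$. There \eqref{eq:BG} reads $\ch_3\le k_++2D(a_0t-\sqrt D)/a_0^2$. So $e_z(w)\ge\lfloor k_+\rfloor$ on this curve, with equality when $\om$ is small.

The function $e_z$ is not homogeneous. Take $z=i\sqrt3\,\ell$ and $w=(0,1,0)$. Then \eqref{eq:BG} gives $e_z(kw)\le k$, and $L\oplus L^{-1}[1]$ shows that $e_z(2w)=2$. But for $B=0$ the tilt semistability of an object with $\ch_1=\ell$ does not depend on $\om$. Letting $\om\to0$ in \eqref{eq:BG} gives $e_z(w)\le0$, and equality holds because $(0,1,0,0)$ is attractive.
\end{exmp}

The same criterion describes the Chern characters of semistable sheaves.

\begin{cor}
Let $H$ be an ample divisor and let $v\in N$ have positive rank. For $t\gg0$ let $z=(b+itH^0)H$, that is $z=bH+itH$, be the point with $Z_z(v)\in\R_{>0}$. There is an $H$-Gieseker semistable sheaf of class $v$ if and only if $v$ has a flow tree at $z-sH$ for small $s>0$. In particular there is one whenever $v$ is attractive.
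\end{cor}

\begin{proof}
The point $z$ lies outside the largest tilt wall for $v$. So the tilt semistable objects $E$ with $\ch_{\le2}(E)=(v_0,v_1,v_2)$ are the torsion free sheaves which are semistable for the reduced Hilbert polynomial modulo constants, and their subobjects of tilt slope zero are the subsheaves with the same truncated polynomial (see \cite[Lemma 2.7]{BMS} and \cite[Section 6]{MS}). On these subsheaves and on points, $\theta(u)=\Im\big(Z_{z-sH}(u)/Z_{z-sH}(v)\big)$ is a positive multiple of $u_3-u_0v_3/v_0$.

We apply Lemma \ref{lem:local} to an object $F$ of class $v$ as in \eqref{eq:triangle}. Since $\theta(T[-1])<0$ for $T\ne0$, it can only be $\sigma_{z-sH}$-semistable if $T=0$. For the same reason it is then enough to test $\theta\le0$ on saturated subsheaves with the same truncated polynomial. This is Gieseker semistability. Now use Theorem \ref{thm:trees}.
\end{proof}

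\section{Wall-Crossing along the Flow}
\label{sec:walls}

In this section we deduce Theorem \ref{thm:trees} from Theorem \ref{thm:exist}. Only the final proof uses Theorem \ref{thm:exist}.

\subsection{Extensions between translates}

\begin{lem}\label{lem:stab}
A closed subgroup of $G$ which fixes the isomorphism class of a non-zero object has codimension at least two.
\end{lem}

\begin{proof}
Otherwise the subgroup contains abelian subvarieties $K\subset X$ and $K'\subset\HX$ of dimension at least two. Restrict a non-zero cohomology sheaf of the object to a coset of $K$ which meets its support. The result is translation invariant, so it is locally free of some rank $k>0$. Taking determinants shows that $P^k|_K$ is trivial for all $P\in K'$. So $K'$ lies in the kernel of $\HX\to\widehat K$, which has dimension at most one. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:ext}
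Let $A,Q\in\PP_z(\phi)$ be non-zero. Suppose that $\chi(A,Q)\le0$ and that $\Hom(A,gQ)=0$ for all $g\in G$. Then $\Ext^1(A,gQ)\ne0$ for some $g\in G$.
\end{lem}

\begin{proof}
Suppose not. By Serre duality, $\Ext^i(A,gQ)$ can then be non-zero only for $i=2,3$. These groups are the cohomology of the fibres of a perfect complex on $G$. So locally on $G$ they are computed by a matrix $\OO^a\to\OO^b$ placed in degrees $2$ and $3$, with $a-b=\chi(A,Q)\le0$.

If $\Ext^3(A,gQ)=\Hom(gQ,A)^*$ is non-zero, then $g$ takes a stable factor of $Q$ to a stable factor of $A$. The stabilizer of a stable object is closed by semicontinuity. So by Lemma \ref{lem:stab} such $g$ lie in a closed subset of codimension at least two. The matrix is surjective away from this subset. Hence $a=b$, and the determinant has no zero.

Therefore $\Ext^*(A,t_x^*Q\otimes P)=0$ for all $(x,P)\in G$. This says that the Poincar\'e FMT of $\mathbf R\mathcal Hom(A,t_x^*Q)$ vanishes for all $x$. So the support of $A$ misses every translate of the support of $Q$, which is absurd.
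\end{proof}

The proof of the next proposition is a variant of Langton's elementary modifications.

\begin{prop}\label{prop:cross}
Let $v$ be the class of a non-zero object of $\PP_z(\phi)$, and let $\theta:N\to\R$ be additive with $\theta(v)=0$. Suppose that $\chi(u,v)\le0$ for every part $u$ of $v$ with $\theta(u)>0$. Then there is $E\in\PP_z(\phi)$ of class $v$ such that $\theta(F)\le0$ for all subobjects $F\subset E$.
\end{prop}

\begin{proof}
For $E\in\PP_z(\phi)$ of class $v$, let $m(E)$ be the maximum of $\theta$ on subobjects of $E$. Let $A\subset E$ be minimal among the subobjects which attain it. As $v$ has finitely many parts, we can choose $(E,A)$ so that $m=m(E)$ is as small as possible, and then so that $|Z_z(A)|$ is as large as possible.

Suppose that $m>0$, so that $A$ and $Q=E/A$ are non-zero. Every subobject of $Q$ has $\theta\le0$, and every non-zero quotient of $A$ has $\theta>0$. Hence $\Hom(A,gQ)=0$ for all $g$. Also $\chi(A,Q)=\chi(\ch(A),v)\le0$. By Lemma \ref{lem:ext} there is a non-split sequence
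\[
0\to gQ\to E'\to A\to0 .
\]
For $F\subset E'$, the number $\theta(F)$ is the sum of $\theta(F\cap gQ)$ and the value of $\theta$ on the image of $F$ in $A$. So $\theta(F)\le m$, with equality only if $F$ surjects onto $A$. By the choice of $m$ we have $m(E')=m$. A minimal subobject $A'\subset E'$ attaining this value surjects onto $A$. The surjection is not an isomorphism, since the sequence does not split. Thus $|Z_z(A')|>|Z_z(A)|$, which contradicts the choice of $(E,A)$.
\end{proof}

\begin{cor}\label{cor:open}
If $v$ is effective at $z_0$, and $\chi(u,v)=0$ for every part $u$ of $v$ at $z_0$, then $v$ is effective on a neighbourhood of $z_0$.
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:cross} with $\theta=\Im\big(Z_z(-)/Z_z(v)\big)$, and then Lemma \ref{lem:local}.
\end{proof}

Call a pair $(v,h)$, with $h=\Im(ce^z)$, \emph{effective} if $v$ is aligned with $h$ and effective at $z$.

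\begin{cor}\label{cor:back}
Suppose that $(v,h+t_0v)$ is effective, where $t_0>0$, and that the segment from $h$ to $h+t_0v$ lies in $\U$. Then $(v,h)$ is effective.
\end{cor}

\begin{proof}
The set of $t\in[0,t_0]$ for which $(v,h+tv)$ is effective is closed by Lemma \ref{lem:local}. So it is enough to show that if $(v,h')$ is effective, then so is $(v,h'-sv)$ for small $s>0$. The class $v$ is aligned with $h'-sv$. A part $u$ of $v$ at $h'$ has $\chi(u,h')=0$, and so
\[
\Im Z_{h'-sv}(u)=-s\,\chi(u,v)
\]
by \eqref{eq:Zh}. Hence Proposition \ref{prop:cross} applies to $\theta=\Im Z_{h'-sv}$, and we conclude by Lemma \ref{lem:local}.
\end{proof}

\subsection{Classes of small mass}

\begin{lem}\label{lem:uniform}
There is $\varepsilon>0$ such that $M_z(v)\ge\varepsilon\|v\|_z$ for all $z\in\HH$ and all $v$ effective at $z$.
\end{lem}

\begin{proof}
The support property gives such a constant on a compact set $K\subset\HH$ with non-empty interior. Let $z\in\HH$. The group $\End(X)_\R^\times$ is transitive on the ample cone, and $\End(X)_\Q^\times$ is dense in it. So there are an isogeny $f:X\to X$, a line bundle $L$ and an integer $k>0$ such that
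\[
z'=\big(f^*z+c_1(L)\big)/k^2\in K .
\]
Let $k_X$ be multiplication by $k$. If $E$ is $\sigma_z$-semistable, then $k_{X*}(f^*E\otimes L)$ is $\sigma_{z'}$-semistable by Proposition \ref{prop:functors}. Each of the three functors multiplies the mass $M$ and the norm by the same factor.
\end{proof}

\begin{prop}\label{prop:light}
Let $0\ne v\in N$. Inside the open set $\{z:M_z(v)<\varepsilon\}$, the locus where $v$ is effective is both open and closed. If $z$ is a point of this locus, then $v$ is attractive, and it is effective along the whole flow line from $z$.
\end{prop}

\begin{proof}
Let $z$ be in the locus and let $u$ be a part of $v$. Then $M_z(u)<M_z(v)<\varepsilon$, so $|\chi(u,v)|\le\|u\|_z\|v\|_z<1$ by Lemma \ref{lem:uniform}. As $\chi(u,v)$ is an integer, it vanishes. The first statement now follows from Corollary \ref{cor:open} and Lemma \ref{lem:local}.

Since $M$ does not increase, $v$ stays effective along the flow line. If $t_\infty$ were finite, $v$ would be effective at a zero of its central charge, by Proposition \ref{prop:flow}(i). So $t_\infty=\infty$, and $v=\lim(h+tv)/t$ is attractive.
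\end{proof}

\begin{prop}\label{prop:spread}
An attractive class $v\in N$ which is effective along one whole flow line is everywhere effective.
\end{prop}

\begin{proof}
By Proposition \ref{prop:attr}, a flow line starts over every point of $\HH$ and has $t_\infty=\infty$. By Corollary \ref{cor:back} it is enough to find one effective point on each of them.

Suppose that $\Delta(v)>0$. Then $v\in\U$, say $v=\Im(ce^{z_v})$. On every flow line $z_t$ converges to $z_v$, because $(h+tv)/t\to v$. So $v$ is effective at $z_v$. By \eqref{eq:Zh}, $v$ is aligned with the point $v\in\U$. Hence so are its parts $u$, which gives $\chi(u,v)=0$. By Corollary \ref{cor:open}, $v$ is effective near $z_v$, as required.

Suppose that $\Delta(v)=0$. Then $\Delta(h+tv)$ has degree at most three in $t$, so $\sqrt S=O(t^{3/4})$. By Proposition \ref{prop:flow}(ii), $M$ decreases to zero on every flow line. Join the starting point of the given flow line to any other point of $\HH$ by a path, and lift it to a path $h(s)$ of points aligned with $v$. By Dini's theorem, for large $t$ we have $M<\varepsilon$ on the whole path $h(s)+tv$. One end of this path is effective, and so the other end is too by Proposition \ref{prop:light}.
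\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trees}]
We show that $\T$ is the set of effective pairs. That set has property (i) of Definition \ref{def:tree} by Theorem \ref{thm:exist}. It has property (ii) because we can take direct sums after an even shift, and property (iii) by Corollary \ref{cor:back}. So it contains $\T$.

Conversely, let $(v,h)$ be an effective pair over $z\in\HH$. If $v$ is attractive there is nothing to prove. Otherwise $t_\infty$ is finite, and $v$ is not effective at the end of the flow line. So there is a largest $t_1<t_\infty$ such that $(v,h+tv)$ is effective for $0\le t\le t_1$. Stability is an open condition, so a semistable object of class $v$ at $z_{t_1}$ is not stable. Hence $v=u+u'$, where $(u,h+t_1v)$ and $(u',h+t_1v)$ are effective. Repeat this for each of $u,u'$ which is not attractive. We have to show that the process stops.

Follow a branch from the root. The mass $M$ drops at each vertex, and Proposition \ref{prop:flow}(iii) applies on each edge. On the other hand, Proposition \ref{prop:light} shows that $M\ge\varepsilon$ at every point of every edge, since the edges carry non-attractive classes. So the image of the branch in $\HH$ has length at most
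\[
R=\delta^{-1}\log\big(M_z(v)/\varepsilon\big).
\]
The closed ball of radius $R$ about $z$ is compact. By Lemma \ref{lem:uniform} and the discreteness of $N$, the masses of effective classes at its points have a lower bound $\mu>0$. Thus $M$ drops by at least $\mu$ at each vertex, and the tree is finite.
\end{proof}

\begin{rem}
The tree constructed in this proof lies over the ball of radius $R$. It has at most $M_z(v)/\mu$ leaves, and its labels have norm at most $M_z(v)/\varepsilon$ somewhere on that ball. So only finitely many labelled trees have to be tested in order to decide whether $v$ is effective at $z$.
\end{rem}

\section{Semistable Objects with Attractive Chern Characters}
\label{sec:exist}

Here we prove Theorem \ref{thm:exist}. An everywhere effective class is attractive by Proposition \ref{prop:attr}, so we only need the converse.

\subsection{Deforming the threefold}
Let $v$ be attractive with $v_0>0$. After a twist by a line bundle we may assume that $H=v_1$ is ample. Regard $H$ as a map $\Gamma_\Q\to\Gamma_\Q^*$ and $v_2$ as a map $\Gamma_\Q^*\to\Gamma_\Q$. Their composite $\varphi\in\End(X)_\Q$ is self-adjoint for the Hermitian form of $H$. So $\Gamma_\R$ is the orthogonal sum of its eigenspaces $W_j$.

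Let $\D$ be the space of complex structures $J$ on $\Gamma_\R$ which commute with $\varphi$ and are polarized by $H$. It is the product of the Siegel spaces of the $W_j$. The class $v$ is a Hodge class on each of the corresponding abelian threefolds $X_J$. It is attractive on each of them by Proposition \ref{prop:attr}, because the semipositivity of $\beta$ is a condition on the eigenvalues of $\beta\circ H$. The quotient $T$ of $\D$ by a torsion free arithmetic group is an irreducible smooth quasi-projective variety, over which the $X_J$ form a projective family.

\begin{lem}\label{lem:dense}
If $v$ is everywhere effective on $X_J$ for a dense set of $J\in\D$, then it is everywhere effective on $X$.
\end{lem}

\begin{proof}
Let $X'$ be a very general member of the family. Its divisor classes are of type $(1,1)$ on every $X_J$, and its ample classes stay ample since their signature cannot change. So $\HH(X')\subset\HH(X_J)$ for all $J$. After a finite \'etale cover of $T$, a rational point $z\in\HH(X')$ is given by $\Q$-divisors on the total space. By Proposition \ref{prop:families}, $v$ is effective at $z$ on $X$. By Lemma \ref{lem:local} the same holds for all $z\in\HH(X')$.

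A flow line of $v$ on $X'$ is also a flow line of $v$ on $X$, and it lies over $\HH(X')$. So Proposition \ref{prop:spread} applies.
\end{proof}

\begin{lem}\label{lem:elliptic}
Let $x_0,y_0\in\Gamma$ and let $m$ be a positive integer. For a dense set of $J\in\D$ there is an elliptic curve $C\subset X_J$ such that some integer multiple of $[C]$ is congruent to $x_0\wedge y_0$ modulo $m$.
\end{lem}

\begin{proof}
Fix $J_0\in\D$, and choose $a\in\Gamma_\R$ with a non-zero component in each $W_j$. There are $x\equiv x_0$ and $y\equiv y_0$ modulo $m\Gamma$ such that a positive multiple of $(x,y)$ is as close as we like to $(a,J_0a)$. Let $x_j,y_j$ be their components in $W_j$. Put $Jx_j=y_j$ and $Jy_j=-x_j$. Extend $J$ to the symplectic complement of $\langle x_j,y_j\rangle$ in $W_j$ by a compatible complex structure close to $J_0$. Then $J\in\D$ is close to $J_0$, and $Jx=y$. So $x$ and $y$ span an elliptic curve $C$, and $x\wedge y$ is a multiple of $[C]$.
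\end{proof}

Therefore, in proving that an attractive class of positive rank is everywhere effective, we may assume that $X$ contains an elliptic curve as in Lemma \ref{lem:elliptic}, for any $x_0,y_0,m$ chosen in advance.

\subsection{Rank one}

\begin{prop}\label{prop:rankone}
Every attractive class $v\in N$ of rank one is everywhere effective.
\end{prop}

\begin{proof}
After a twist, $v=(1,0,-\beta,-n)$ with $\beta$ semipositive and $n^2\le4\Pf(\beta)$. There are three cases.

\medskip\noindent(i) Suppose that $n\ne0$. Then $\beta$ has type $(d_1,d_2,d_3)$ with $d_i>0$. We use induction on $|n|$. Assume first that a prime $p$ divides $n$ and two of the $d_i$, say $d_2$ and $d_3$. Let $f:X\to X'$ be the isogeny given by the lattice $\Gamma+\Z e_1/p$. Then
\[
v=f^*(1,0,-\beta',-n/p),
\]
where $\beta'$ has type $(d_1,d_2/p,d_3/p)$. The class on $X'$ is integral and attractive. So we are done by induction and Proposition \ref{prop:functors}(ii).

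Now assume that there is no such prime. We show that $\DT(v)\ne0$. By Theorem \ref{thm:DT}(i) we may compute it on a product $C_1\times C_2\times C_3$ of elliptic curves, with $\beta=\sum d_i[C_i]$. Apply \eqref{eq:move} with $C=C_3$, and then twist so that $c_1=0$ again. The effect is
\[
(d_1,d_2,d_3;n)\longmapsto(d_1,\ d_2,\ d_3+kn+k^2d_1d_2;\ n+2kd_1d_2).
\]
No prime factor of $d_1d_2$ divides both $d_3$ and $n$. So we can choose a large $k$ for which the new $d_3$ is prime to $d_1d_2$. It is still true that $n\neq0$, and that no prime divides $n$ and two of the $d_i$. Doing the same with $C_2$, we make $d_2$ prime to $d_1d_3$. Now the $d_i$ are pairwise coprime, so $\beta$ has type $(1,1,d_1d_2d_3)$. Parts (ii) and (iii) of Theorem \ref{thm:DT} finish this case.

\medskip\noindent(ii) Suppose that $n=0$ and $\beta*\beta\ne0$. By Lemmas \ref{lem:dense} and \ref{lem:elliptic} we may assume that there is an elliptic curve $C$ with $[C]*\beta*\beta\ne0$. The divisor class $D=[C]*\beta$ is pulled back from $X/C$, so $D^3=0$. Also $D\cdot\beta\ne0$. Applying \eqref{eq:move} with $k=1$ and twisting by $D$ gives the class
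\[
\big(1,\ 0,\ -\beta-D^2/2,\ -D\cdot\beta\big),
\]
which is covered by (i).

\medskip\noindent(iii) Suppose that $n=0$ and $\beta*\beta=0$. The sheaf $\OO_X$ is the FMT of a skyscraper sheaf, so it is semistable for all $z$. This settles the case $\beta=0$. Otherwise $\beta=d[C]$ for an elliptic curve $C$ and some $d>0$. Choose an isogeny $f:C\times Y\to X$ extending the inclusion of $C$. The sheaf $\OO_{C\times 0}$ is an FMT of a skyscraper sheaf, so $\OO_C=f_*\OO_{C\times0}$ is also semistable for all $z$.

Let $\om_C,\om_Y$ be ample classes on the factors, and define $z$ by $f^*z=i(s\,\om_C+\om_Y)$ with $s>0$. Then $Z_z(\OO_X)=-iV$ and $Z_z(\OO_C[-1])=-i\,\om\cdot C$ have the same argument. So $v$ is effective at $z$, by taking a direct sum. Moreover $M_z(v)$ is a constant multiple of $\sqrt s$. Taking $s$ small, we conclude by Propositions \ref{prop:light} and \ref{prop:spread}.
\end{proof}

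\subsection{Reduction of the rank}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $v\in N$ be attractive. By taking direct sums we may assume that $v$ is primitive. There is a line bundle $L$ with $\chi(\ch(L),v)\ne0$. So after a twist, the Poincar\'e FMT and a shift, we may assume that $r=v_0$ is positive. The case $r=1$ is Proposition \ref{prop:rankone}.

If $r>1$, let $j\in\{1,2,3\}$ be the smallest index with $v_j\not\equiv0$ modulo $r$. It exists because $v$ is primitive, and twisting by a line bundle does not change it. We argue by induction on $(r,j)$ in the lexicographic order, for all abelian threefolds at once.

The Pontryagin product with $x_0\wedge y_0$ is the contraction of forms with $x_0$ and $y_0$. So there are $x_0,y_0\in\Gamma$ with $(x_0\wedge y_0)*v_j\not\equiv0$ modulo $r$. By Lemmas \ref{lem:dense} and \ref{lem:elliptic} we may assume that $X$ contains an elliptic curve $C$ with
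\[
[C]*v_j\not\equiv0\pmod r .
\]

Suppose that $j\ge2$. Then $r$ divides $v_1$, and we can twist so that $v_1=0$. The class $v+[C]*v$ has components $v_i+[C]*v_{i+1}$. So it has rank $r$ and index $j-1$. It is the image of $v$ under the autoequivalence \eqref{eq:move}, and the induction applies.

Suppose that $j=1$. After a twist, $d=v_1\cdot C$ is positive and not divisible by $r$. Let $g=\gcd(r,d)<r$. Every unit modulo $d/g$ lifts to a unit modulo $d$. So there are positive integers $a,c$ with
\[
ad-cr=g,\qquad\gcd(c,d)=1,
\]
and then $\gcd(a,c)=1$ as well. Let $Y$ be the moduli space of stable sheaves $F$ of rank $a$ and degree $c$ on the fibres of $X\to X/C$. It is a fine moduli space, because $F$ and its twist by $v_1$ have the coprime Euler characteristics $c$ and $c+ad$. It is three-dimensional and homogeneous under $G$, so it is an abelian threefold. By \cite[Theorem 1.2]{BrM} the universal sheaf gives an equivalence $\Psi:D^b(Y)\to D^b(X)$. The rank of $\Psi^{-1}(v)$ is
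\[
\chi(v,\ch(F))=rc-ad=-g .
\]
So $-\Psi^{-1}(v)$ is a primitive attractive class of rank $g<r$, and the induction applies again. This completes the proofs of Theorems \ref{thm:exist}, \ref{thm:trees} and \ref{thm:optimal}.
\end{proof}

\section{Twisted Abelian Threefolds}
\label{sec:twisted}

Let $\alpha$ be a Brauer class on $X$, and let $\mathsf B\in H^2(X,\Q)$ be a lift of it. Choose $m>0$ with $m\mathsf B$ integral, and let $\pi:\widetilde X\to X$ be the covering with group $\Gamma/m\Gamma$. An $\alpha$-twisted sheaf $E$ is the same as a sheaf $\pi^*E$ on $\widetilde X$ with a projective action of this group, for a fixed cocycle with commutator $\exp(2\pi i\mathsf B)$. Define $\ch(E)\in N_\Q$ by $\pi^*\ch(E)=\ch(\pi^*E)$. With the sign of $\mathsf B$ suitably normalized, it lies in
\[
N(X,\alpha)=N_\Q\cap e^{-\mathsf B}H^{2*}(X,\Z),
\]
the lattice of integral Hodge classes of $(X,\alpha)$ (see \cite{HS,HP}).

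Call $E\in D^b(X,\alpha)$ $\sigma_z$-semistable if $\pi^*E$ is $\sigma_{\pi^*z}$-semistable. As in \cite{MMS}, this defines a continuous family of stability conditions with the support property. They are given by the double tilt of twisted sheaves. That construction is carried out in families in \cite{HP}, so Proposition \ref{prop:families} holds for twisted families as well. Note here that a rational class $B$ can be absorbed into $\mathsf B$.

\begin{thm}\label{thm:twisted}
Theorems \ref{thm:exist}, \ref{thm:trees} and \ref{thm:optimal} hold for $D^b(X,\alpha)$, with $N(X,\alpha)$ in place of $N$.
\end{thm}

\begin{proof}
Section \ref{sec:flow} only involves $N_\R$. In Section \ref{sec:walls} we replace $G$ by $\widetilde X\times\HX$. Lemmas \ref{lem:stab} and \ref{lem:uniform} follow by applying them to $\pi^*E$. The other proofs there use Serre duality, the integrality of $\chi$, and the fact that $\mathbf R\mathcal Hom$ of two objects is an ordinary complex on $X$. So they are unchanged. It remains to show that an attractive class $v\in N(X,\alpha)$ is everywhere effective.

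We first make the rank non-zero. For a line bundle $L$ on the dual of $\widetilde X$, conjugate $(-)\otimes L$ by the Poincar\'e FMT. The resulting autoequivalence of $D^b(\widetilde X)$ is a convolution. So it commutes with translations, and it acts on $D^b(X,\alpha)$, where it permutes the $\sigma_z$ up to the action of $\C$ by Proposition \ref{prop:functors}(iii). On $N_\Q$ it is the exponential of a nilpotent operator which is linear in $c_1(L)$. Hence it preserves $N(X,\alpha)$ if $c_1(L)$ is sufficiently divisible. The rank of the image of $v$ is a non-zero polynomial in $c_1(L)$. So we may assume that $v_0>0$, and then that $H=v_1$ is ample.

Form the family $X_J$, $J\in\D$, as in Section \ref{sec:exist}. With a level $m$ structure on $T$, the class $\mathsf B$ makes it a twisted family, and Lemma \ref{lem:dense} holds with the same proof. Suppose that some $b\in\mathsf B+H^2(X,\Z)$ is of type $(1,1)$ on $X_J$. Then there is a twisted line bundle on $X_J$ with Chern character $e^{-b}$. Tensoring with it identifies the untwisted category with the twisted one, together with their lattices and their families of stability conditions. So $v$ is everywhere effective on $X_J$ by Theorem \ref{thm:exist}.

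We show that such $J$ are dense by Green's argument (see \cite[Section 5.3.4]{Voi}). Fix $J_0\in\D$, and choose unitary coordinates $\zeta_1,\zeta_2,\zeta_3$ for $H$ which diagonalize $\varphi$. The deformations $d\zeta_j\mapsto d\zeta_j+\kappa_j\,d\bar\zeta_j$ stay in $\D$. To first order, they give a real class $\lambda=i\sum\lambda_{jk}\,d\zeta_j\wedge d\bar\zeta_k$ a $(0,2)$-part whose components are, up to a common factor,
\[
\lambda_{jk}\kappa_j-\lambda_{kj}\kappa_k\qquad(j<k).
\]
This linear map of $\kappa\in\C^3$ has determinant $\pm2i\,\Im(\lambda_{12}\lambda_{23}\lambda_{31})$, which is non-zero for a general Hermitian matrix $(\lambda_{jk})$. By the implicit function theorem, the classes which are of type $(1,1)$ somewhere in a given neighbourhood of $J_0$ contain an open cone in $H^2(X,\R)$. This cone meets $\mathsf B+H^2(X,\Z)$, as required.
\end{proof}

The lattice points of the open cone $\U$ generate $N(X,\alpha)$. So we obtain the following, which was proved in \cite{HP} when the Hodge-theoretic index of $\alpha$ is the square of its period.

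\begin{cor}
Every class in $N(X,\alpha)$ is the Chern character of an object of $D^b(X,\alpha)$. That is, the integral Hodge conjecture holds for every twisted abelian threefold.
\end{cor}

\end{document}
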